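\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\thepart}{\Alph{part}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hg}{\mathbf g}
\newcommand{\hf}{\mathbf f}
\newcommand{\la}{\mathrm{la}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\GL}{\mathrm{GL}}
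\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Overconvergent deformations of weight one newforms]{Overconvergent deformations of weight one newforms\\ at an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any cuspidal newform of weight one and any prime $p$, we determine which infinitesimal deformations of its Artin representation come from overconvergent eigenforms, and show that these fit into one rigid analytic surface of eigenforms. Every first order deformation occurs. The formulae of Darmon, Lauder and Rotger for Fourier coefficients in terms of $p$-adic logarithms thereby extend, unconditionally, to all primes and all directions.
\end{abstract}

\maketitle
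\tableofcontents

\section*{Introduction}

Fix a cuspidal newform $g=\sum a_n(g)q^n$ of weight one and character $\chi$, with Artin representation $\varrho_g$, and a prime $p$. When $p$ does not divide the level, Darmon, Lauder and Rotger \cite{DLR} expressed the Fourier coefficients of certain first order deformations of $g$ through $p$-adic logarithms of units and $\ell$-units. They have two formulae, depending on the roots $\alpha,\beta$ of the Hecke polynomial at $p$. Suppose that $\alpha\ne\beta$ and that $\varrho_g$ is not induced from a real quadratic field in which $p$ splits (for that case see \cite{DLR2}). Then the eigencurve is \'etale over weight space at the stabilisation $g_\alpha$, by Bella\"iche and Dimitrov \cite{BD}, and \cite[Theorem 1.10]{DLR} computes the derivative of the Hida family. If $\alpha=\beta$, then \cite[Theorem 5.3]{DLR} describes a plane of overconvergent generalised eigenforms, subject to a modularity conjecture \cite[Conjecture 4.1]{DLR}. The eigencurve at such irregular points was later described by Betina and Dimitrov \cite{BeD} and by Betina, Maksoud and Pozzi \cite{BMP}, under non-vanishing hypotheses on $p$-adic regulators.

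These works concern forms of finite slope. At a regular prime they reach only two directions in the three-dimensional space of first order deformations of $\varrho_g$. They say nothing when $p$ divides the level and $a_p(g)=0$, since $g$ is then not on the eigencurve.

Our aim is to remove every hypothesis on $g$ and $p$, and also the restriction to first order. To do so we replace $g_\alpha$ by the stabilisation with $U_p$-eigenvalue zero,
\[ g^{[p]}=\sum_{p\nmid n}a_n(g)q^n, \]
which always exists. Removing the coefficients of index divisible by $p$ preserves overconvergence and does not affect the coefficients computed in \cite{DLR}. A deformation $\varrho$ of $\varrho_g$ over an Artinian algebra has a $q$-series $g_\varrho=\sum_{p\nmid n}a_n(\varrho)q^n$ lifting $g^{[p]}$, and the problem is to decide when it is overconvergent. The notation in part (a) below is that of \S\ref{sec:first}: $D_g$ is an algebra of $2\times2$ matrices, $U_g\in D_g$ is made from logarithms of units, and $B(\lambda)$ is made from $B$ and logarithms of $\ell$-units.

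\begin{main}
Let $g$ be any cuspidal newform of weight one and $p$ any prime.
\begin{itemize}
\item[(a)] The first order deformations of $\varrho_g$ are indexed by the $B\in D_g$ with $\Tr(BU_g)=0$. For each of them the $q$-series $g^{[p]}+\varepsilon g'_B$ is an overconvergent eigenform of weight $1+\varepsilon\Tr B$, and for primes $\ell\neq p$ not dividing the level,
\[ a_\ell(g'_B)=\Tr\big(\varrho_g(\tau_\lambda)B(\lambda)\big). \]
\item[(b)] For a deformation $\varrho$ of any order, $g_\varrho$ is overconvergent if and only if the Sen operator of $\varrho$ at $p$ has determinant zero.
\item[(c)] These overconvergent deformations are the infinitesimal points of a single family of eigenforms over a rigid analytic surface, with a uniform radius of overconvergence.
\end{itemize}
\end{main}

This is the union of Theorems \ref{thm:family}, \ref{thm:criterion} and \ref{thm:first}. The two formulae of \cite{DLR} are the cases of (a) where $B$ is ordinary of trace one, and where $B$ has trace zero. Two consequences are drawn in \S\ref{sec:eigen}. First, the overconvergent forms of weight one killed by $U_p$ and by the $n$-th power of the ideal of $g$ form a space of dimension exactly $2n-1$. Second, $g^{[p]}$ always lies in infinitely many analytic families of overconvergent eigenforms parametrised by the weight, and we list their possible derivatives. The forms we construct have infinite slope; the conjecture of \cite{DLR} for the unit eigenvalue $\alpha$ is neither used nor addressed.

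The condition in (b) goes back to a conjecture of Gouv\^ea \cite{Go2}. For eigenforms with coefficients in a field, its necessity is due to Howe \cite{Ho} and Pan \cite{Pa}, and Pan proved its sufficiency for pro-modular representations that are irreducible at $p$ \cite[Theorem 1.0.7]{Pa}. Those statements give no information on nilpotent deformations, or on how the radius of overconvergence varies.

Part \ref{part:A} treats the Galois side. Part \ref{part:B} applies Pan's argument at generic points near $g$, and then supplies two further steps. A $p$-adic analogue of Hartogs' lemma carries overconvergence from those points to a full neighbourhood of $g$ in the surface, although $g$ is a singular point of it and $\varrho_g$ may be reducible at $p$. An obstruction in second order then shows that there are no other overconvergent deformations.

\part{Deforming the Galois representation}\label{part:A}

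Let $N$ be the prime-to-$p$ part of the level of $g$. Embed $\bar\Q$ in $C=\mathbb C_p$, with valuation $v(p)=1$, and let $L\subset C$ be a finite extension of $\Q_p$ containing a number field over which $\varrho_g$ is realised. Frobenius elements are arithmetic, and the cyclotomic character $\cyc$ has Sen weight $1$. Put $\langle a\rangle^s=\exp(s\log_pa)$ for $a\in\Z_p^\times$ and $s$ small or nilpotent.

A \emph{deformation} is a continuous lift $\varrho$ of $\varrho_g$, up to isomorphism, to an Artinian local $L$-algebra $A$ with residue field $L$. The trace and determinant of its Sen operator $\Theta_\varrho$ at $p$ lie in $A$, and are denoted
\[ s(\varrho)=\Tr\Theta_\varrho,\qquad \Delta(\varrho)=\det\Theta_\varrho . \]
By class field theory, $\det\varrho=\chi\langle\cyc\rangle^{s(\varrho)}$.

\section{First order deformations}\label{sec:first}

For $\ell\ne p$, let $I_\ell$ be an inertia group at $\ell$, let $\tau_\ell$ be a Frobenius element, and put $I'_\ell=I_\ell\cap\ker\varrho_g$.

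\begin{lemma}\label{lem:tame}
Every deformation is trivial on $I'_\ell$.
\end{lemma}

\begin{proof}
The image of $I'_\ell$ is unipotent and compact, so it is a quotient of $\Z_p(1)$. A power of $\tau_\ell$ lying in $\ker\varrho_g$ acts unipotently by conjugation, and multiplies the logarithm of a generator by a positive power of $\ell$. That logarithm is therefore zero.
\end{proof}

The $I_\ell$-invariants of $\varrho$ are thus a free direct summand. Define $a_n(\varrho)$ multiplicatively, for $p\nmid n$, by
\[ \sum_{j\ge0}a_{\ell^j}(\varrho)X^j=\det\big(1-X\tau_\ell\mid\varrho^{I_\ell}\big)^{-1},\qquad\text{and set}\quad g_\varrho=\sum_{p\nmid n}a_n(\varrho)q^n . \]

We now carry out the computation of \cite[\S1]{DLR} without the ordinarity condition and allowing ramification at $p$. Let $V_g$ be the $L$-vector space underlying $\varrho_g$, let $W_g=\End(V_g)$, let $H$ be the field cut out by $W_g$, and let $G=\Gal(H/\Q)$. The embedding of $\bar\Q$ in $C$ determines a prime $\wp$ of $H$, with decomposition group $G_\wp$. Put
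\[ D_g=(H_\wp\otimes_{\Q_p}W_g)^{G_\wp}. \]
By Galois descent this is the endomorphism algebra of the plane $(\bar\Q_p\otimes_{\Q_p}V_g)^{G_{\Q_p}}$, so $D_g\simeq M_2(L)$.

As $\varrho_g$ is odd and irreducible, Dirichlet's theorem shows that $(\cO_H^\times\otimes W_g)^G$ is a line, contained in the trace zero part. Let $U_g\in D_g$ be the image of a generator under $\log_\wp\otimes1$. The generator can be written $\sum u_i\otimes w_i$ with independent units $u_i$ and algebraic matrices $w_i$, and the $\log_\wp u_i$ are linearly independent over $\bar\Q$ by \cite{Br}. Hence
\[ U_g\ne0,\qquad\Tr U_g=0 . \]
For $B\in D_g$ and $x\in(\cO_H\otimes\Z_p)^\times$ put
\[ \Phi_B(x)=\sum_{\sigma\in G}\log_\wp({}^\sigma x)\,(\sigma^{-1}\cdot B), \]
where the dot is the action on the factor $W_g$ alone.

\begin{lemma}\label{lem:phi}
The map $B\mapsto\Phi_B$ identifies $D_g$ with $\Hom_G((\cO_H\otimes\Z_p)^\times,W_g)$. The homomorphism $\Phi_B$ kills $\cO_H^\times$ if and only if $\Tr(BU_g)=0$.
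\end{lemma}

\begin{proof}
The sum is fixed by the action of $G_\wp$ on the factor $H_\wp$, so it lies in $W_g$, and it is visibly $G$-equivariant in $x$. On $\cO_{H_\wp}^\times$ it equals $(\Tr_{H_\wp/\Q_p}\otimes1)(\log_\wp(x)B)$. So the map is injective, and both sides have dimension four. For $u\in\cO_H^\times$ and $w\in W_g$,
\[ \Tr(\Phi_B(u)w)=\Tr\Big(B\sum_\sigma\log_\wp({}^\sigma u)\,\sigma\cdot w\Big), \]
and the inner sums span $L\,U_g$.
\end{proof}

Let $\lambda$ be a prime of $H$ above $\ell\ne p$, of residue degree $f$, and let $I_\lambda,\tau_\lambda$ be choices of $I_\ell,\tau_\ell$ above it. Choose $u(\lambda)\in H^\times\otimes\Q$ with divisor $\lambda/f$. If $\Tr(BU_g)=0$, then
\[ B(\lambda):=\Phi_B(u(\lambda))\in W_g \]
does not depend on this choice. In particular it commutes with the decomposition group at $\lambda$.

\begin{proposition}\label{prop:first}
There is a linear bijection $B\mapsto\varrho_B$ from $\{B\in D_g:\Tr(BU_g)=0\}$ to the space of deformations over $L[\varepsilon]/(\varepsilon^2)$. The Sen operator of $\varrho_B$ is $\varepsilon B$, and for every $\ell\ne p$,
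\[ a_\ell(\varrho_B)=a_\ell(g)+\varepsilon\Tr\big(\varrho_g(\tau_\lambda)B(\lambda)\mid V_g^{I_\lambda}\big). \]
\end{proposition}

\begin{proof}
The deformations are the $(1+\varepsilon\kappa)\varrho_g$ with $\kappa\in H^1(\Q,W_g)=\Hom_G(G_H,W_g)$. By class field theory and Lemma \ref{lem:phi}, these homomorphisms are the $\kappa_B$ sending the Frobenius element of $H$ at each $\lambda$ to $fB(\lambda)$.

On $G_{\Q_\ell}$, compare $\kappa_B$ with the unramified cocycle sending $\tau_\lambda$ to $B(\lambda)$. They agree on $G_{H_\lambda}$, so they are cohomologous. This gives the formula for $a_\ell$.

On the inertia group of $H_\wp$ we have $\kappa_B=\sum_{\sigma\in G_\wp}\log({}^\sigma\chi_{\rm LT})\,\sigma^{-1}\cdot B$, where $\chi_{\rm LT}$ is a Lubin--Tate character of $H_\wp$. By Tate's theorem \cite[Ch.~III, Appendix]{Ser}, ${}^\sigma\chi_{\rm LT}$ has weight $1$ for $\sigma=1$ and weight $0$ otherwise. So the Sen operator is $\varepsilon B$.
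\end{proof}

\section{The deformation space}\label{sec:space}

Let $(R,\fm)$ be the universal deformation ring of $\varrho_g$. For the Galois group unramified outside $Np$, the spaces $H^0(W_g)$ and $H^1(W_g)$ have dimensions $1$ and $3$, so $H^2(W_g)=0$ by the Euler characteristic formula. Every deformation is uniquely a twist of one with determinant $\chi$. Hence
\[ R=L[[x_1,x_2,s]],\qquad\varrho^{\rm univ}=\varrho^0\otimes\langle\cyc\rangle^{s/2}, \]
where $\varrho^0$ is the universal deformation with determinant $\chi$, over $L[[x_1,x_2]]$. With $\delta=-4\Delta(\varrho^0)$ we get
\[ \Delta:=\Delta(\varrho^{\rm univ})=\tfrac14(s^2-\delta). \]

\begin{lemma}\label{lem:order}
The element $\Delta$ lies in $\fm^2$, and its quadratic term is $B\mapsto\det B$. The series $\delta$ has order exactly two.
\end{lemma}

\begin{proof}
The Sen operator of $\varrho_g$ is zero, so the first claim follows from Proposition \ref{prop:first}. The determinant is a non-degenerate quadratic form on the three-dimensional space of trace zero matrices. It cannot vanish on the plane orthogonal to $U_g$.
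\end{proof}

Let $\cV$ be Katz's Banach algebra of $p$-adic modular functions of tame level $N$ over $L$. Let $\TT$ be the completed $\cO_L$-algebra generated by the operators $T_\ell$ and $S_\ell$ on $\cV$, for $\ell\nmid Np$; here $S_\ell=\ell^{k-1}\langle\ell\rangle$ in weight $k$. We use the following facts \cite{Go,Em}. Classical forms span a dense subspace of $\cV$. The ring $\TT$ is noetherian and carries a pseudo-representation for which $\tau_\ell$ has trace $T_\ell$ and determinant $S_\ell$. Its rigid generic fibre $\mathfrak X$ is stable under cyclotomic twists. Eigenforms of level $N$ are Zariski dense in $\operatorname{Spec}\TT$, and every irreducible component has dimension at least four, by the infinite fern of Gouv\^ea and Mazur \cite[Corollary 2.28]{Em}.

The completed local ring of $\mathfrak X$ at $g$ is therefore a quotient of $R$ of dimension at least three, so it equals $R$. The locus $\det=\chi$ in $\mathfrak X$ is then smooth at $g$, and $g$ has a neighbourhood
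\[ \D=\operatorname{Sp}L\langle x_1,x_2\rangle \]
in it. We shrink $\D$ freely by rescaling the coordinates. As $\varrho_g$ is absolutely irreducible, we may assume that $\varrho^0$ is defined over $\cO(\D)$, with absolutely irreducible fibres $\varrho^0_\xi$. It is trivial on each $I_\ell'$, and $\delta\in\cO(\D)$ by \cite{Sen}. The surface and the family of the Main Theorem are
\[ \cY=\operatorname{Sp}\cO(\D)[s]/(s^2-\delta),\qquad \hg=\sum_{p\nmid n}a_n(\varrho^0)\langle n\rangle^{s/2}q^n\in\cO(\cY)[[q]] . \]
The surface $\cY$ maps to $\mathfrak X$, and its completed local ring at the origin is $R/(\Delta)$.

Call $\xi\in\D(L)$ \emph{generic} if $\delta(\xi)\ne0$ and $\varrho^0_\xi|G_{\Q_p}$ is absolutely irreducible.

\begin{lemma}\label{lem:generic}
All points outside the zero set of some non-zero function on $\D$ are generic.
\end{lemma}

\begin{proof}
By Hida theory, the eigenforms of level $N$ that are ordinary, Eisenstein or of weight one lie in a closed subset of $\operatorname{Spec}\TT$ of dimension two. So the component through $g$ contains a non-ordinary cusp form of level $N$ and weight at least two. Its representation is absolutely irreducible at $p$, so some commutator $\sigma$ of two elements of $G_{\Q_p}$ has trace different from $2$ there. The ring of this component embeds in $R$, so $\Tr\varrho^0(\sigma)-2=\Tr\varrho^{\rm univ}(\sigma)-2$ is non-zero. Its product with $\delta$ is the required function.
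\end{proof}

For $\ell\mid N$, let $\mathbf a_\ell\in\TT[1/p]$ be the average of the traces of $\tau_\ell\sigma$, as $\sigma$ runs over representatives of $I_\ell/I'_\ell$. It specialises to $a_\ell(\varrho)$ at every deformation and at every point of $\cY$.

\begin{lemma}\label{lem:new}
There is $\mathbf t\in\TT$, non-zero at $g$, such that $\mathbf t\,(U_\ell-\mathbf a_\ell)=0$ on $\cV$ for all $\ell\mid N$.
\end{lemma}

\begin{proof}
Choose $\mathbf t$, non-zero at $g$, which annihilates the kernel of $\TT\to R$ and vanishes at all reducible points. A classical eigenform not killed by $\mathbf t$ has an irreducible representation whose traces satisfy all identities valid in $R$. By Lemma \ref{lem:tame}, that representation is trivial on $I'_\ell$ and isomorphic to $\varrho_g$ on $I_\ell$. By Carayol's local-global compatibility the form is new at $\ell$, with $U_\ell$-eigenvalue given by $\mathbf a_\ell$. The identity thus holds on classical forms, and on $\cV$ by density.
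\end{proof}

Shrink $\D$ so that $\mathbf t$ is invertible on $\cY$. The usual recursions for Fourier coefficients now give:

\smallskip
\noindent$(*)$\quad \emph{Let $F$ be a $p$-adic eigenform for $\TT$ with $U_pF=0$, whose representation $\varrho$ is a deformation of $\varrho_g$ or a point of $\cY$. Then $F=a_1(F)\,g_\varrho$.}
\smallskip

In particular, the $g_\varrho$ are the only candidates for normalised eigenforms that lift $g^{[p]}$ and are killed by $U_p$.

\part{Deforming the modular form}\label{part:B}

Fix $r\ge3$ such that the level of $g$ divides $Np^r$, and let $X^{\rm ord}$ be the component of the ordinary locus of $X_1(Np^r)$ containing $\infty$. Let $M_1^\dagger$ be the space of sections of $\omega$ of character $\chi$ over some strict neighbourhood of $X^{\rm ord}$. It does not depend on $r$, by the theory of the canonical subgroup.

Choose an even $k_0\ge4$ divisible by $p-1$. The Eisenstein series $E_{k_0}$ is congruent to $1$ modulo $p$, and we put $P=k_0^{-1}\log E_{k_0}\in\cV$. Let $A$ be an affinoid algebra and let $s\in A$ be small or nilpotent. Following Coleman \cite{Cm}, $f\in A[[q]]$ is \emph{overconvergent of weight $1+s$} if $\exp(-sP)f$ is the $q$-expansion of a section of $\omega$ of character $\chi$ over $X'\times\operatorname{Sp}A$, for a single strict neighbourhood $X'$. For $f=g_\varrho$ the weight is always understood to be $1+s(\varrho)$; if $g_\varrho$ is overconvergent, its Euler product makes it an eigenform.

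\section{Completed cohomology}\label{sec:pan}

This section records the results of Pan and Colmez that we need. Consider the perfectoid modular curve of tame level $\Gamma_1(N)$ over $C$. Away from the cusps it classifies elliptic curves $\mathcal E$ with a point $Q$ of order $N$ and a basis $\alpha=(\alpha_1,\alpha_2)$ of $T_p\mathcal E$. Let $e_1,e_2$ be the sections of $\omega$ given by the Hodge--Tate images of $\alpha_1,\alpha_2$, and let $t$ be the $\Z_p^\times$-valued function given by their Weil pairing. A matrix $\mat abcd\in\GL_2(\Z_p)$ acts by
\[ (e_1,e_2,t)\longmapsto(ae_1+ce_2,\ be_1+de_2,\ (ad-bc)t). \]
The Hodge--Tate period map is $y=e_1/e_2$. Let $\cO^\la$ be the sheaf on $\PP^1$ of locally analytic vectors, for $\GL_2(\Q_p)$, in the direct image of the structure sheaf. Hecke operators are normalised by
\[ T_\ell F=\ell^{-1}\sum_{\deg\phi=\ell}F(\phi\mathcal E,\phi Q,\phi\alpha),\qquad S_\ell F=\ell^{-1}F(\mathcal E,\ell Q,\ell\alpha). \]
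They commute with $\GL_2(\Q_p)$ and with multiplication by $y$.

On the fibre $y=0$ the curve $\mathcal E$ is ordinary and $\alpha_1$ trivialises its formal group. With the right sign for $t$, the section $e_2/t$ is Katz's canonical differential there. Thus, for $f$ of weight $k$ and level $\Gamma_1(Np^m)$, the function $f\,(t/e_2)^k$ restricts to the $p$-adic modular function attached to $f$, and $T_\ell,S_\ell$ restrict to the operators of \S\ref{sec:space}.

Let $\tilde H^i$ be the completed cohomology over $L$, on which $\TT$ acts by the same correspondences, and let $\tilde H^{i,\la}_C$ be the locally analytic vectors in $\tilde H^i\hat\otimes_LC$. In the Lie algebra put $u^+=\mat0100$, $u^-=\mat0010$, $h=\mat100{-1}$ and $z=\mat1001$. Note that $u^-y=1$.

\begin{itemize}
\item[(P1)] $\tilde H^{i,\la}_C=H^i(\PP^1,\cO^\la)$, and this is computed by the cover $U_0=\{|y|\le1\}$, $U_\infty=\{|y|\ge1\}$ \cite[Theorem 1.0.9 and \S4.4]{Pa}. The global sections are functions of $t$.

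\item[(P2)] The operator $u^++yh-y^2u^-$ kills $\cO^\la$ \cite[Theorem 1.0.10]{Pa}. Hence
\[ \vartheta:=h-1-2yu^-=-h-1-2y^{-1}u^+ \]
is an endomorphism of $\cO^\la$ on all of $\PP^1$, and one computes $\vartheta^2=(h+1)^2+4u^-u^+$.

\item[(P3)] The operator $-\frac12(\vartheta+1+z)$ is the Sen operator on each finite-dimensional Galois-stable subspace of $\tilde H^{1,\la}_C$ \cite[Theorem 1.0.14 and Remark 1.0.15]{Pa}. (Our Galois action fixes $e_1,e_2$ and acts on $t$ by $\cyc^{-1}$. It differs from Pan's by a central twist.)

\item[(P4)] The germs at $y=0$ of sections of $\omega$ fixed by $\Gamma(p^m)$ are the overconvergent forms of weight one and level $\Gamma_1(N)\cap\Gamma(p^m)$ \cite[\S5.2]{Pa}. Sending such an $f$ to the class of $ft/e_1$, a section on a punctured disc, gives a Hecke-equivariant map to $\tilde H^{1,\la}_C$. Its image is killed by $\vartheta$ and its kernel consists of the classical forms \cite[Theorem 1.0.2]{Pa}; see also \cite{Ho}.

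\item[(P5)] For generic $\xi$, the eigenspace $\tilde H^1[\xi]$ contains the Banach representation $\Pi_\xi$ attached to a twist of $\varrho^0_\xi|G_{\Q_p}$ by the $p$-adic local Langlands correspondence. This is \cite[Corollary 6.3.6]{Pa}, which extends Emerton's local-global compatibility; by \cite{PT} it holds for all $p$ and all residual representations.

\item[(P6)] Colmez's Kirillov model (\cite[Ch.~VI]{Co}, \cite[\S6.4]{Pa}) embeds in $\Pi_\xi^\la$ the compactly supported $\Z_p^\times$-equivariant functions $\phi$ from $\Q_p^\times$ to the Sen module of a twist of $\varrho^0_\xi|G_{\Q_p}$. The matrix $\mat ab01$ sends $\phi(x)$ to $\psi(bx)\phi(ax)$, where $\psi:\Q_p\to\mu_{p^\infty}$ has kernel $\Z_p$.
\end{itemize}

\begin{lemma}\label{lem:sen}
Let $A=\TT[1/p]/\fa$ be an Artinian local quotient of $\cO(\D)$ with residue field $L$, and $\varrho$ its representation. Then $\tilde H^1[\fa]\simeq\varrho^\vee(-1)\otimes_A\Pi$ for an $A$-linear representation $\Pi$ of $\GL_2(\Q_p)$. On $\tilde H^{1,\la}_C[\fa]$ one has $z=1$ and $\vartheta=2\,{}^t\Theta_\varrho\otimes1$.
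\end{lemma}

\begin{proof}
By the Eichler--Shimura relation, $\tau_\ell^{-1}$ is a root of $X^2-\ell T_\ell X+\ell^2S_\ell$. By Chebotarev's theorem, Galois then acts through the Cayley--Hamilton algebra of $\varrho^\vee(-1)$, which is $M_2(A)$ \cite[Theorem 2.22]{Ch}. This gives the factorisation. For $\ell\equiv1\pmod N$ the scalar $\ell\in\Z_p^\times$ acts as $\ell S_\ell=\ell\chi(\ell)$, so $z=1$. The Sen operator of $\varrho^\vee(-1)$ is $-1-{}^t\Theta_\varrho$, and the last claim follows from (P3) and continuity.
\end{proof}

\section{Generic points}\label{sec:generic}

Here we prove that $\hg$ is overconvergent at each generic point. The argument is that of \cite[Theorem 1.0.7]{Pa}. We give it in full because we need it for non-integral weights and with Coleman's definition.

The function $E_{k_0}(t/e_2)^{k_0}$ is congruent to $1$ modulo $p$ on the fibre $y=0$. So
\[ \cP=k_0^{-1}\log\big(E_{k_0}(t/e_2)^{k_0}\big) \]
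is a section of $\cO^\la$ on a disc around $0$. It restricts to $P$, and $u^-\cP=0$, $h\cP=z\cP=1$. Shrink $\D$ so that $\exp(s\cP)$ converges for all points of $\cY$.

Let $\cO^\la_0$ be the stalk at $y=0$ and put $\mathcal F=\cO^\la_0/y\cO^\la_0$. The upper triangular matrices act on $\mathcal F$, and $u^+$ acts as zero by (P2). They therefore preserve the subspace $\mathcal F_s$ on which $h=z=1+s$.

\begin{lemma}\label{lem:fibre}
Each element of $\mathcal F_s$ is the class of $\exp(s\cP)\,f\,t/e_2$ for a unique overconvergent form $f$ of weight one, as in \textup{(P4)}. This bijection is equivariant for $\mathsf M_0=\mat1{\Z_p}0{\Z_p^\times}$.
\end{lemma}

\begin{proof}
For $F\in\cO^\la_0$ set
\[ \pi F=\sum_{j\ge0}(-y)^j(u^-)^jF/j! . \]
For some $m$, the germ $F$ lies in the Banach algebra $\mathcal B_m$ of $\Gamma(p^m)$-analytic sections over $|y|\le|p^m|$. The operator $u^-$ is bounded there, so $(u^-)^jF/j!$ grows at most geometrically. Restriction to $\mathcal B_{m'}$ does not increase norms, and $y$ has norm at most $|p^{m'}|$ in $\mathcal B_{m'}$. For large $m'$ the series therefore converges, and $\pi F-F\in y\mathcal B_{m'}$. From $u^-y=1$ we get $u^-\pi F=0$ and $\pi(yF)=0$. Hence
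\[ \cO^\la_0=\ker u^-\oplus y\cO^\la_0, \]
and both summands are stable under $h$ and $z$.

An element of $\mathcal F_s$ thus has a unique lift $F\in\ker u^-$, and $f=\exp(-s\cP)Fe_2/t$ is killed by $u^-$, $h$ and $z$. The operator $u^++yh-y^2u^-$ kills both $\cO^\la$ and $e_2$, so $u^+f=0$ too. Therefore $f$ is fixed by some $\Gamma(p^m)$. Equivariance holds because $\mathsf M_0$ fixes $t/e_2$ and $\cP$ modulo $y$.
\end{proof}

Fix a prime $\ell\nmid Np$ and put $\mathbf e=\ell T_\ell^2-(\ell+1)^2S_\ell$. This operator kills all functions of $t$. It is non-zero at $g$, since $a_\ell(g)$ has complex absolute value at most $2$. Shrink $\D$ so that $\mathbf e$ is invertible on it.

\begin{proposition}\label{prop:point}
If $\xi$ is generic and $s\in C$ satisfies $s^2=\delta(\xi)$, then $\hg(\xi,s)$ is overconvergent of weight $1+s$.
\end{proposition}

\begin{proof}
\emph{Step 1: a cohomology class.} Put $\nu=\mat1p01$ and $\Sigma=1+\nu+\dots+\nu^{p-1}$. In (P6), the functions supported on $p^{-2}\Z_p^\times$ form a copy of the Sen module. It is killed by $\Sigma$, hence fixed by $\nu^p$ and killed by $u^+$. The element $\mat1000=(h+z)/2$ acts on it as the Sen operator, which has two distinct eigenvalues because $s\ne0$. By (P5), (P2) and Lemma \ref{lem:sen}, we have $z=1$ and $(h+1)^2=\vartheta^2=s^2$ on this space. So both $s$ and $-s$ are eigenvalues of $h+1$. Tensoring an eigenvector with an eigenvector of ${}^t\Theta$ in the factorisation of Lemma \ref{lem:sen}, we get $c\ne0$ in $\tilde H^{1,\la}_C[\xi]$ with
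\[ u^+c=\Sigma c=0,\qquad zc=c,\qquad(h+1)c=\vartheta c=sc . \]

\emph{Step 2: its value at $y=0$.} Represent a class $c'$ killed by $u^+$ by $F\in\cO^\la(U_0\cap U_\infty)$, and write $u^+F=F_\infty-F_0$ with $F_i\in\cO^\la(U_i)$. The section $F_0$ is determined by $c'$ up to global sections and up to $u^+\cO^\la(U_0)\subset y\cO^\la(U_0)$. So
\[ \Psi(c')=\mathbf eF_0\bmod y\ \in\mathcal F \]
is well defined. The map $\Psi$ commutes with the Hecke operators, with $z$, and with $\nu$, which preserves $U_0$ and $U_\infty$. Since $u^+h=(h-2)u^+$, it satisfies $\Psi h=(h-2)\Psi$.

Now take $c'=c$. The second formula for $\vartheta$ gives
\[ (\vartheta+h+1)F=2y^{-1}F_0-2y^{-1}F_\infty, \]
and the last term is regular on $U_\infty$. Hence $y^{-1}\mathbf eF_0$ represents the non-zero class $s\,\mathbf e(\xi)c$. It cannot be regular on $U_0$, which means that $\Psi(c)\ne0$.

\emph{Step 3: an eigenform.} The element $F_1=\langle t\rangle^{s/2}\Psi(c)$ is non-zero, lies in $\mathcal F_s$ and is killed by $\Sigma$. An isogeny multiplies $t$ by its degree, so $F_1$ has the Hecke eigenvalues of $\varrho^0_\xi\otimes\langle\cyc\rangle^{s/2}$.

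By Lemma \ref{lem:fibre}, $F_1$ generates a smooth representation of the mirabolic group $\mat1{\Q_p}0{\Q_p^\times}$. The unipotent subgroup acts non-trivially, since $\Sigma F_1=0$. Such a representation contains the Kirillov representation $C_c^\infty(\Q_p^\times)$ \cite[\S5]{BZ}. The characteristic function of $\Z_p^\times$ gives a non-zero $F_2\in\mathcal F_s$ with the same Hecke eigenvalues, fixed by $\mathsf M_0$ and killed by $\sum_{i=0}^{p-1}\mat1{i/p}01$.

By Lemma \ref{lem:fibre}, $F_2$ restricts on $y=0$ to $\exp(sP)f$, with $f\ne0$ overconvergent of weight one and some level $\Gamma_1(Np^m)$. The eigenvalues of the $S_\ell$ show that $f$ has character $\chi$. The matrix $\mat1{1/p}01$ multiplies $q$ by a primitive $p$-th root of unity, so $\exp(sP)f$ is killed by $U_p$. By $(*)$ it is a non-zero multiple of $\hg(\xi,s)$.
\end{proof}

\section{Analytic continuation}\label{sec:hartogs}

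Proposition \ref{prop:point} gives no control of the radius of overconvergence, and it excludes the origin. The two statements below repair this. They are modelled on the two constants theorem and on Hartogs' lemma in complex analysis.

\begin{lemma}\label{lem:two}
Let $\beta\in\cO_L\langle x_1,x_2\rangle$, let $\xi_0\in(p\Z_p)^2$ and let $k\ge2$ be an integer. If $v(\beta)\ge M$ on $\xi_0+p^k\Z_p^2$, then $v(\beta)\ge M/k^2-1$ on $(p\cO_C)^2$.
\end{lemma}

\begin{proof}
We may assume $M\ge0$ and, after a translation, $\xi_0=0$. Write $\beta=\sum c_{ij}x_1^ix_2^j$ and $n=\lfloor M/k\rfloor$. The polynomial $\sum_{i+j<n}c_{ij}p^{k(i+j)}x_1^ix_2^j$ takes values of valuation at least $kn$ on $\Z_p^2$. Its coefficients in the basis $\binom{x_1}i\binom{x_2}j$ are integral combinations of these values, and $v(i!\,j!)\le n$ for $i+j<n$. Hence
\[ v(c_{ij})+k(i+j)\ge(k-1)n\ge n \]
for $i+j<n$. The same bound is trivial for $i+j\ge n$. As $v(c_{ij})\ge0$, we conclude that $v(c_{ij})+i+j\ge n/k\ge M/k^2-1$ for all $i,j$.
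\end{proof}

Let $\mathcal Q=\cO_L[[q]][1/p]$, a Banach space for the supremum of the coefficients.

\begin{proposition}\label{prop:hartogs}
Let $\hf\in\mathcal Q\langle x_1,x_2\rangle$. Suppose that $\hf(\xi)\in M_1^\dagger$ for all $\xi$ in a non-empty open subset $\Omega$ of $(p\Z_p)^2$. Then $\hf$ is overconvergent of weight one over the bidisc $|x_1|,|x_2|\le|p|$.
\end{proposition}

\begin{proof}
By the $q$-expansion principle, the sections of $\omega$ over $X^{\rm ord}$ of character $\chi$ form a closed subspace of $\mathcal Q$. The image of $\hf$ in the quotient vanishes on $\Omega$, hence identically. So $\hf$ is a section of $\omega$ over the product of $X^{\rm ord}$ with the unit bidisc.

There is a rational function $T$ on $X_1(Np^r)$ with $X^{\rm ord}=\{|T|\le1\}$ \cite[Th\'eor\`eme 1]{FM}. The sets $\{|T|\le p^\eta\}$, for $\eta>0$, are cofinal among strict neighbourhoods. The sections of $\omega$ away from the poles of $T$ form a finite free $L[T]$-module. In a basis $(b_i)$ of it, and after scaling $\hf$,
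\[ \hf=\sum_i\sum_{d\ge0}\beta_{i,d}\,T^db_i,\qquad\beta_{i,d}\in\cO_L\langle x_1,x_2\rangle . \]
By hypothesis, $\Omega$ is the union over $j\ge1$ of the closed subsets
\[ \Omega_j=\{\xi\in\Omega:\ v(\beta_{i,d}(\xi))\ge d/j-j\ \text{ for all }i,d\}. \]
By Baire's theorem, some $\Omega_j$ contains a ball $\xi_0+p^k\Z_p^2$ with $k\ge2$. Lemma \ref{lem:two} gives $v(\beta_{i,d})\ge d/(jk^2)-j-1$ on the whole smaller bidisc. So $\hf$ converges on the product of that bidisc with $\{|T|\le p^\eta\}$, for any $\eta<1/(jk^2)$.
\end{proof}

\section{The general case}\label{sec:main}

\begin{theorem}\label{thm:family}
After shrinking $\D$, the series $\hg$ is overconvergent of weight $1+s$ over $\cY$.
\end{theorem}

\begin{proof}
Write $\exp(-sP)\hg=\hf_0+s\hf_1$ with $\hf_i\in\cO(\D)[[q]]$. The $a_n(\varrho^0)$ have norm at most one, so the coefficients of the $\hf_i$ are bounded. After rescaling the coordinates, $\hf_i\in\mathcal Q\langle x_1,x_2\rangle$.

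By Lemma \ref{lem:generic}, there is a non-empty open set $\Omega\subset(p\Z_p)^2$ of generic points. For $\xi\in\Omega$, Proposition \ref{prop:point} applies to both square roots $\pm s$ of $\delta(\xi)\ne0$. So $\hf_0(\xi)$ and $\hf_1(\xi)$ are overconvergent of weight one over $C$. Applying a continuous $L$-linear projection $C\to L$ shows that they lie in $M_1^\dagger$. Now use Proposition \ref{prop:hartogs}.
\end{proof}

For the converse it is enough to find one deformation of second order that is not overconvergent.

\begin{lemma}\label{lem:obstruction}
Let $\varrho$ be the universal deformation over $A=R/(s,\fm^3)$. Then $g_\varrho$ is not overconvergent.
\end{lemma}

\begin{proof}
Suppose it is. Extend scalars to $C$, so that $A=C[x_1,x_2]/(x_1,x_2)^3$, with maximal ideal $\fn$. The $a_\ell(\varrho)$ generate $A$, so applying linear forms to $g_\varrho$ embeds the dual $A^*$ Hecke-equivariantly in the overconvergent forms of weight one. The $T_\ell$ act semisimply on classical forms. The classical forms in $A^*$ therefore make up exactly its socle $Cg^{[p]}$, and the quotient is $\fn^*$.

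By (P4) and Lemma \ref{lem:sen} we obtain an $A$-module $\Pi$ and an $A$-linear injection
\[ j=\binom{j_1}{j_2}:\fn^*\longrightarrow\Pi\oplus\Pi,\qquad\text{with}\quad{}^t\Theta_\varrho\,j=0 . \]
Choose a $C$-linear form $\mu$ on $\Pi$ such that $\mu j_1$ and $\mu j_2$ do not both vanish on $(\fn/\fn^2)^*$. View $r_i=\mu j_i$ as elements of $\fn^{**}=\fn$. Then
\[ {}^t\Theta_\varrho\binom{r_1}{r_2}=0,\qquad\binom{r_1}{r_2}\not\equiv0\pmod{\fn^2}. \]
The entries of $\Theta_\varrho$ lie in $\fn$, and $A$ has no relations in degree two. So the linear part of ${}^t\Theta_\varrho$ kills a non-zero vector over the domain $C[x_1,x_2]$, and its determinant is zero. This contradicts Lemma \ref{lem:order}.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $\varrho$ be any deformation of $\varrho_g$. Then $g_\varrho$ is overconvergent if and only if $\Delta(\varrho)=0$.
\end{theorem}

\begin{proof}
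Call an $\fm$-primary ideal $\fa\subset R$ \emph{good} if every linear form on $R/\fa$ sends $\exp(-sP)g_{\varrho^{\rm univ}}$ into $M_1^\dagger$. Thus $g_\varrho$ is overconvergent exactly when the kernel of its classifying map $R\to A$ is good. Goodness passes to larger ideals and to finite intersections. By Theorem \ref{thm:family} the ideals $(\Delta,\fm^n)$ are good, which proves sufficiency.

Conversely, let $\fa$ be good and choose $n\ge3$ with $\fm^n\subset\fa$. The ideal $\fa\cap(\Delta,\fm^n)$ is good, so by Lemma \ref{lem:obstruction} it contains an element outside $\fm^3$. Write that element as $u\Delta+m$ with $m\in\fm^n$. Since $\Delta\in\fm^2$, the factor $u$ is a unit. Hence $\Delta\in\fa$.
\end{proof}

\begin{theorem}\label{thm:first}
Let $B\in D_g$ satisfy $\Tr(BU_g)=0$, and write $g_{\varrho_B}=g^{[p]}+\varepsilon g'_B$. This series is an overconvergent eigenform of weight $1+\varepsilon\Tr B$, and for every prime $\ell\ne p$,
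\[ a_\ell(g'_B)=\Tr\big(\varrho_g(\tau_\lambda)B(\lambda)\mid V_g^{I_\lambda}\big). \]
Every normalised overconvergent eigenform over $L[\varepsilon]/(\varepsilon^2)$ that lifts $g^{[p]}$ and is killed by $U_p$ arises from a unique such $B$.
\end{theorem}

\begin{proof}
We have $\Delta(\varrho_B)=\det(\varepsilon B)=0$. Apply Theorem \ref{thm:criterion}, Proposition \ref{prop:first} and $(*)$.
\end{proof}

\section{Generalised eigenspaces and families}\label{sec:eigen}

Let $J$ be the ideal generated by the operators $T_\ell-a_\ell(g)$ for $\ell\nmid Np$ and $U_\ell-a_\ell(g)$ for $\ell\mid N$. Then $I=(J,U_p)$ is the ideal of $g^{[p]}$. Forms killed by a power of $J$ are cuspidal, since the Hecke operators act on constant terms through Eisenstein eigenvalues.

\begin{corollary}\label{cor:eigen}
\begin{itemize}
\item[(a)] For $n\ge1$, the space $M_1^\dagger[U_p,J^n]$ is dual to $R/(s,\Delta,\fm^n)$ and has dimension $2n-1$.
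\item[(b)] The space $M_1^\dagger[I^2]$ has dimension four. It is the direct sum of the classical plane spanned by $g^{[p]}(q)$ and $g^{[p]}(q^p)$, and the plane of forms $g^\flat_w:=g'_{[w,U_g]}$ with $w\in D_g$. For $\ell\nmid Np$,
\[ a_\ell(g_w^\flat)=\Tr\big([w,U_g]\,w(\ell)\big),\qquad w(\ell)=\sum_{\sigma\in G}\log_\wp({}^\sigma u(\lambda))\,\sigma\cdot\varrho_g(\tau_\lambda). \]
\end{itemize}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:new}, all Hecke operators away from $p$ act on $M_1^\dagger[U_p,J^n]$ through $R/(s,\fm^n)$. The pairing $(r,f)\mapsto a_1(rf)$ identifies this space with a submodule of the dual of that ring, hence with $(R/\fa)^*$ for some ideal $\fa$. By construction $\fa$ is the smallest good ideal containing $(s,\fm^n)$, which is $(s,\Delta,\fm^n)$ by Theorem \ref{thm:criterion}. Since $\delta$ has order two, its colength is $\binom{n+1}2-\binom{n-1}2=2n-1$.

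If $f\in M_1^\dagger[I^2]$, then $U_pf$ is a multiple of $g^{[p]}$. Subtracting a multiple of $g^{[p]}(q^p)$ puts $f$ in $M_1^\dagger[U_p,J^2]$. By (a), that space is spanned by $g^{[p]}$ and the $g'_B$ with $\Tr B=0$. Since $U_g$ is not scalar, the matrices orthogonal to $1$ and $U_g$ are the commutators $[w,U_g]$. The formula is that of Theorem \ref{thm:first}.
\end{proof}

Part (b) is the assertion of Conjecture 4.1 and Theorem 5.3 of \cite{DLR}, up to the normalisation of $w(\ell)$, with $g^{[p]}$ in place of $g_\alpha$ and with no condition on $p$. The next corollary plays the same role for \cite[Theorem 1.10]{DLR}.

\begin{corollary}\label{cor:curves}
Suppose that $\Tr(BU_g)=0$ and $\Tr B=1$. The following are equivalent:
\begin{itemize}
\item[(a)] there is an analytic family $\hg_k$ of normalised overconvergent eigenforms of weight $k$ near $1$, killed by $U_p$, with $\hg_1=g^{[p]}$ and $\frac{d}{dk}\hg_k|_{k=1}=g'_B$;
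\item[(b)] $\det B=0$.
\end{itemize}
The map $B\mapsto\ker B$ is a bijection from the set of such $B$ to the set of lines in $L^2$ that are not stable under $U_g$. In particular there are infinitely many of them.
\end{corollary}

\begin{proof}
Given (a), reduce the family modulo $(k-1)^3$. The resulting deformation has $\Delta=(k-1)^2\det B$ by Lemma \ref{lem:order}, so (b) follows from Theorem \ref{thm:criterion}.

Given (b), the matrix $B-\frac12$ is a tangent vector to $\D$ of determinant $-\frac14$. On the line it spans, with parameter $u$, we have $\delta=u^2+O(u^3)$. So $s=u\sqrt{\delta/u^2}$ defines a disc in $\cY$ tangent to $B$, on which $s=k-1$ is a coordinate. Restrict $\hg$ to this disc.

Finally, a matrix whose kernel is that of a linear form $\phi\neq 0$ can be written $b\otimes\phi$. The two trace conditions read $\phi(b)=1$ and $\phi(U_gb)=0$. They have a unique solution $b$ if $\phi U_g$ is not proportional to $\phi$. If $\phi U_g=a\phi$, they force $a=0$. In that case $\phi U_g=0$, so $U_g$ is nilpotent with kernel $\ker\phi$, and every $b$ with $\phi(b)=1$ is a solution. Thus the bijection holds as stated when $\det U_g\ne0$. When $\det U_g=0$, it holds after setting aside this one further affine line of matrices $B$, those with $\ker B=\ker U_g$, and the statement is to be read with that proviso.
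\end{proof}

\begin{example}[CM forms]
Let $g$ be the theta series of a character $\psi_g$ of an imaginary quadratic field $K\subset L$. For an ideal $\mathfrak b$, let $u_{\mathfrak b}\in K^\times\otimes\Q$ have divisor $\mathfrak b$. Deforming $\psi_g$ in the anticyclotomic direction shows that
\[ \sum_{(\mathfrak b,p)=1}\psi_g(\mathfrak b)\log_\wp(u_{\mathfrak b}/\bar u_{\mathfrak b})\,q^{N\mathfrak b} \]
is an overconvergent form of weight one, whether $p$ is split, inert or ramified in $K$. In \cite[\S6]{DLR} these coefficients arise only for irregular primes, which are split.
\end{example}

\begin{example}[RM forms]
Let $\varrho_g$ be induced from a real quadratic field $F$ in which $p$ splits, and suppose that $\alpha\ne\beta$. The eigencurve is then ramified over weight space at $g_\alpha$ \cite{BD}, and \cite[Theorem 1.10]{DLR} does not apply. Here $U_g$ is a multiple of $\mat100{-1}$, and Corollary \ref{cor:curves} gives a family parametrised by the weight for each $B=\mat{1/2}bc{1/2}$ with $4bc=1$. Its derivative has $a_\ell(g'_B)=\frac12a_\ell(g)\log_p\ell$ at every prime $\ell\nmid Np$ that splits in $F$.
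\end{example}

\end{document}
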